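# The triangulation flip walk has relaxation time Ω(n^{8/5})

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous conjectured that the flip walk on triangulations of a convex $n$-gon has relaxation time of order $n^{3/2}$. We disprove this, even up to logarithmic factors, by showing that the relaxation time is at least $cn^{8/5}$. The same bound holds for the branch-rotation walk on cladograms. The proof adapts the old and young leaves of Chen, Deutsch and Elizalde to obtain a renormalization inequality for the Dirichlet form.

## 1. Introduction

The *flip walk* on triangulations of a convex polygon picks a uniformly random diagonal and replaces it by the other diagonal of the surrounding quadrilateral. Its relaxation time is $t_{\rm rel}=1/(1-\lambda_2)$, where $\lambda_2$ is the second largest eigenvalue of the transition matrix.

Aldous [1, 2] conjectured that $t_{\rm rel}=\Theta(n^{3/2})$. The conjecture is also stated with logarithmic factors allowed [4]. In [2] he poses the problem together with its analogue for the *branch-rotation* (nearest neighbour interchange) walk on cladograms.

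**Previous results.** The best known lower bound for triangulations was $\Omega(n^{3/2})$, due to Molloy, Reed and Steiger [10]; see [6, §5] for its spectral form. The upper bound on the mixing time was improved to $O(n^5\log n)$ by McShine and Tetali [9], then to $O(n^3\log^3n)$ by Eppstein and Frishberg [7]. In 2026, Alev, Frishberg, Sarantis and Tetali [3] gave the bound $\widetilde O(n^2)$ for both relaxation and mixing times. For cladograms, Spade, Herbei and Kubatko [12] proved $t_{\rm rel}=O(n^4)$.

We show that the conjectured exponent is wrong.

**Theorem 1.** *There is $c>0$ such that, for all $n\ge3$, the flip walk on triangulations of a convex $(n+1)$-gon and the branch-rotation walk on rooted cladograms with $n$ leaves both satisfy*
$$t_{\rm rel}\ \ge\ c\,n^{8/5}.$$

Their mixing times are therefore also $\Omega(n^{8/5})$, because $t_{\rm mix}\ge(t_{\rm rel}-1)\ln2$ [8, Theorem 12.5]. The proof constructs a test function, so it covers every symmetric variant in which each flip has probability $O(1/n)$, including the lazy walks.

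**Method.** Chen, Deutsch and Elizalde [5] divide the leaves of a plane tree into old and young ones and encode the tree by a 2-Motzkin path. The old leaves account for a Dyck path, into which red and blue horizontal steps are inserted freely. Weights can then be placed on the horizontal steps without affecting the Dyck path.

We use this factorization with two changes: the old leaves are chosen at random, and each horizontal step carries a whole tree of young leaves. The Dyck path encodes a smaller tree, the *core*. An edge of the core can flip only when its run of horizontal steps is empty.

A run of length $k$ changes at rate proportional to $k$, which gives the conductances of the radial part of a planar random walk. We therefore apply the logarithmic cutoff familiar from two-dimensional capacity estimates. Over a large fixed ratio of scales, this beats the $n^{3/2}$ scaling by a constant factor. The core is again uniformly distributed, so the gain can be iterated.

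## 2. Trees and flips

A *tree with $n$ leaves* has a root of degree one, $n$ other vertices of degree one (the leaves), and $n-1$ branch vertices of degree three. It has $2n-1$ edges. An edge is *inner* if it joins two branch vertices, and for $n\ge2$ there are $n-2$ inner edges. Two distinct edges are *adjacent*, or *neighbours*, if they share a vertex. An inner edge has four neighbours.

We treat two models together.

* **Plane model ($b=2$).** The two children of each branch vertex are ordered, and the leaves are numbered $1,\dots,n$ from left to right. These trees are dual to triangulations of an $(n+1)$-gon.
* **Labelled model ($b=3$).** The leaves are labelled $1,\dots,n$ and children are unordered. These are the rooted cladograms.

Write $\Omega_n$ for the set of trees, with the uniform measure.

Contracting an inner edge $e$ creates a vertex of degree four, at which four *branches* meet. This vertex can be expanded back into an edge in $b$ ways, the *resolutions* of $e$. A *flip at $e$* replaces the current resolution by another one. The new edge keeps the name $e$, and all other edges keep their names. A flip at $e$ changes adjacency only between pairs of neighbours of $e$.

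The walks of Theorem 1 perform a uniformly random one of the $(b-1)(n-2)$ available flips. Put
$$\mathcal E_n(f)=\frac1{|\Omega_n|}\sum_{\{T,T^*\}}\big(f(T)-f(T^*)\big)^2,$$
where the sum is over unordered pairs related by a flip. The variational formula for the spectral gap reads
$$t_{\rm rel}=(b-1)(n-2)\max_{f\text{ nonconstant}}\frac{\operatorname{Var}f}{\mathcal E_n(f)}.\tag{1}$$

For an inner edge $e$ of $t\in\Omega_m$, let $P_ef(t)$ be the mean of $f$ over the $b$ resolutions of $e$, and let $Q_e=1-P_e$. The identity $\sum_{i<j}(x_i-x_j)^2=b\sum_i(x_i-\bar x)^2$ for $b$ numbers gives
$$\mathcal E_m(f)=b\;\mathbb E\sum_{e\text{ inner}}\big(Q_ef(t)\big)^2.\tag{2}$$

Let $X$ be a set of pairwise non-adjacent inner edges of $t$. They can be resolved independently. We call the resulting set of $b^{|X|}$ trees the *$X$-cube* of $t$. On functions on this cube, with the uniform measure, the $P_e$ for $e\in X$ are commuting orthogonal projections. Write $P_J=\prod_{e\in J}P_e$. Expanding $f$ in a common orthonormal eigenbasis shows that, for $J,H\subseteq X$,
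$$\|P_J(1-P_H)f\|_2^2\le\sum_{g\in H}\|Q_gf\|_2^2 .\tag{3}$$

## 3. Old and young leaves

Fix $4\le m\le n$. Given $T\in\Omega_n$ and an $m$-subset $S$ of its leaves, call the leaves in $S$ *old* and the others *young*. Take the subtree spanned by $S$ and the root, suppress its vertices of degree two, and renumber its leaves in increasing order. The result is the *core* $t=T|_S\in\Omega_m$.

Each edge $e$ of $t$ corresponds to a path in $T$. Let $r_e\ge0$ be the number of interior vertices of this path. From each interior vertex hangs a *young tree*, all of whose leaves are young. In the plane model, colour it red or blue according as it hangs to the left or to the right.

To see the encoding of [5] in the plane model, read the spanned subtree in preorder. Write an up step for each branch vertex, a coloured horizontal step for each vertex of degree two, and a down step for each old leaf but the last. This gives a 2-Motzkin path with $m-1$ up steps. Its underlying Dyck path encodes $t$, and the $r_e$ are the lengths of its $2m-1$ possibly empty horizontal runs.

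The uniformity of the core in the next lemma is classical; see [11].

**Lemma 2.** *Let $T$ and $S$ be independent and uniform, and let $q\ge\sqrt{m/n}$.*

1. *The core $t$ is uniform on $\Omega_m$, and the probability of a pair $(t,r)$ depends only on $|r|=\sum_er_e$.*
2. *In the plane model, given $(t,r)$, the colours are independent and fair.*
3. *For distinct inner edges $e_1,\dots,e_j$ of $t$ and any $k_1,\dots,k_j\ge0$,*
$$\mathbb P(r_{e_1}=k_1,\dots,r_{e_j}=k_j\mid t)\le q^j.$$

*Proof.* A pair $(T,S)$ is equivalent to a core together with a sequence of young trees on each edge, having $n-m$ leaves in total. In the plane model each young tree has an arbitrary colour, which proves part 2. In the labelled model we also choose $S$ and distribute the remaining labels among the young trees.

Coloured plane trees have ordinary generating function $1-\sqrt{1-4x}$, counted by leaves. Labelled trees have exponential generating function $1-\sqrt{1-2x}$. After rescaling $x$, both become $Y=1-\sqrt{1-x}$. So in both models the probability of $(t,r)$ is proportional to $[x^{n-m}]Y^{|r|}$. This proves part 1.

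With $s=k_1+\dots+k_j$, the probability in part 3 equals
$$\frac{[x^{n-m}]\,Y^s(1-Y)^{-(2m-1-j)}}{[x^{n-m}]\,(1-Y)^{-(2m-1)}}.$$
The series $Y$ has nonnegative coefficients, so $Y^s/(1-Y)\le1/(1-Y)$ coefficientwise. Since $2m-1-j\ge1$, the probability is at most
$$\frac{[x^{n-m}](1-x)^{-(2m-1-j)/2}}{[x^{n-m}](1-x)^{-(2m-1)/2}}
=\prod_{i=m}^{n-1}\Big(1-\frac j{2i-1}\Big)\le\prod_{i=m}^{n-1}\Big(\frac{2i-2}{2i-1}\Big)^j.$$
Finally $\big(\frac{2i-2}{2i-1}\big)^2\le\frac{i}{i+1}$, so the product is at most $(m/n)^{j/2}$. ∎

**Lemma 3.** *With $S$ fixed, a flip of $T$ that changes $(t,r)$ is of one of the following types.*

* *A **core flip** flips an inner edge $e$ of $t$ with $r_e=0$ and leaves $r$ unchanged.*
* *A **slide** moves one young tree from an edge of $t$ to an adjacent edge and leaves $t$ unchanged.*
* *A **merge** joins two consecutive young trees on an edge of $t$, and a **split** is its inverse. Both leave $t$ unchanged.*

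*If $e$ is inner and $r_e=k\ge1$, there are $2(b-1)$ slides off $e$. The expected number of merges on $e$, given $(t,r)$, is $(b-1)(k-1)/2$.*

*Proof.* Count how many of the four branches at the flipped edge contain the root or an old leaf.

If all four do, the flip is a core flip. If three do, the fourth is a young tree attached next to a branch vertex of the core, and the flip slides it past that vertex.

If two do, the other two branches are either paired into one young tree or are consecutive young trees on one edge of the core. The flip splits them, merges them, or exchanges their order. An exchange does not change $(t,r)$.

If only one does, the flip takes place inside a young tree.

The path corresponding to $e$ has $k+1$ edges. Each of its two end edges gives $b-1$ slides. Each of the other $k-1$ edges lies between two consecutive young trees. It gives exactly one merge in the labelled model. In the plane model it gives a merge exactly when the two colours agree, which has conditional probability $1/2$. ∎

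## 4. Lifting a function from $\Omega_m$ to $\Omega_n$

Fix an integer $L\ge1$ and set
$$h=\sum_{k=1}^L\frac1{k+7},\qquad
\delta_k=\begin{cases}\dfrac1{h(k+7)}&1\le k\le L,\\[4pt] 0&\text{otherwise,}\end{cases}\qquad a_k=\sum_{i>k}\delta_i .$$
Then
$$a_0=1,\qquad \sum_{k\ge0}a_k=\sum_k k\delta_k\le\frac Lh,\qquad\sum_k(k+7)\delta_k^2=\frac1h.\tag{4}$$

For a set $B$ of inner edges of $t$, let $I(t,B)$ be the set of edges of $B$ with no neighbour in $B$.

**Lemma 4.** *A flip at an edge $g\in B$ does not change $I(t,B)$.*

*Proof.* The four neighbours of $g$ lie outside $I(t,B)$ both before and after the flip. Every other edge, including $g$, keeps its set of neighbours. ∎

Given $T\in\Omega_n$, construct a random tree $t'\in\Omega_m$ as follows.

1. Choose $S$ uniformly, and form $(t,r)$.
2. Put each inner edge $e$ of $t$ into a set $A$ independently with probability $a_{r_e}$.
3. Resolve each edge of $I(t,A)$ independently and uniformly, obtaining $t'$.

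For $f:\Omega_m\to\mathbb R$, define
$$Rf(T)=\mathbb E[f(t')\mid T].$$

**Lemma 5.** *If $T$ is uniform, so is $t'$. Consequently $\|Rf\|_1\le\|f\|_1$.*

*Proof.* By Lemma 2(1), the probability of $(t,A)$ depends only on $|A|$. By Lemma 4, the pairs $(t,A)$ are partitioned into classes by letting $t$ range over its $I(t,A)$-cube. The probability is constant on each class, and step 3 resamples uniformly within the class. Hence $(t',A)$ has the same law as $(t,A)$. The norm bound follows from Jensen's inequality. ∎

The next inequality is the main estimate.

**Proposition 6.** *Let $q\ge\sqrt{m/n}$ and $\rho=qL/h$. For every $f:\Omega_m\to\mathbb R$,*
$$\mathcal E_n(Rf)\le q\left(4\rho+\frac{b-1}{2bh}(1+4\rho)\right)\mathcal E_m(f).$$

*Proof.* Put
$$\Phi(t,B)=P_{I(t,B)}f(t).$$
Let $G(t,r)$ be the mean of $\Phi(t,A)$ when $A$ is drawn as in step 2. This is defined for every nonnegative integer vector $r$, and it depends only on the inner coordinates of $r$.

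The value $Rf(T)$ is the mean of $G(t,r)$ over $S$. By Jensen's inequality,
$$\mathcal E_n(Rf)\le\frac12\,\mathbb E\sum_{T^*}\big(G(t,r)-G(t^*,r^*)\big)^2=\Sigma_0+\Sigma_1 .$$
Here $T^*$ ranges over the flips of $T$, and $(t^*,r^*)$ is formed from $(T^*,S)$. The term $\Sigma_0$ collects the core flips, and $\Sigma_1$ collects all other flips. Below, sums over $e$ and $g$ run over inner edges of $t$, and $g\sim e$ denotes adjacency.

**Step 1: symmetry of the weights.** A *triple* is $(t,B,e)$, where $B$ is a set of inner edges of $t$ and $e\in B$. For any nonnegative function $\gamma$ and any function $F$ of triples,
$$\mathbb E\sum_e\gamma(r_e)F(t,A\cup\{e\},e)=\sum_{(t,B,e)}w\cdot F(t,B,e),\tag{5}$$
where
$$w=\frac1{|\Omega_m|}\,\mathbb E\Big[\gamma(r_e)\prod_{g\in B\setminus\{e\}}a_{r_g}\prod_{g\notin B}(1-a_{r_g})\ \Big|\ t\Big].$$
By Lemma 2(1), the weight $w$ depends on the triple only through $|B|$. It is therefore constant when $t$ varies over a cube. This lets us apply (3) one cube at a time inside (5).

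**Step 2: core flips.** If $r_e=0$, then $e\in A$, since $a_0=1$. By Jensen's inequality,
$$\Sigma_0\le\mathbb E\sum_e\mathbf 1_{\{r_e=0\}}F(t,A\cup\{e\},e),\qquad
F(t,B,e)=\frac12\sum_{t^*}\big(\Phi(t,B)-\Phi(t^*,B)\big)^2,$$
where $t^*$ ranges over the flips of $t$ at $e$.

Write $I=I(t,B)$ and $X=I\cup\{e\}$. The edges of $X$ are pairwise non-adjacent, and flips at them preserve $I$ by Lemma 4. So the triples are partitioned into $X$-cubes.

On such a cube $\Phi=P_If$, and the mean of $F$ is $b\|Q_eP_If\|_2^2$. This is zero if $e\in I$, and is at most $b\|Q_ef\|_2^2$ otherwise. By (5),
$$\Sigma_0\le b\;\mathbb E\sum_e\mathbf 1_{\{r_e=0,\ e\notin I(t,A)\}}\big(Q_ef(t)\big)^2.$$
The event in the indicator requires a neighbour of $e$ to lie in $A$. By Lemma 2(3) and (4), its probability given $t$ is at most
$$\sum_{g\sim e}\sum_{k\ge0}\mathbb P(r_e=0,\ r_g=k\mid t)\,a_k\le4q^2L/h=4q\rho .$$
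Using (2), we obtain
$$\Sigma_0\le4q\rho\,\mathcal E_m(f).\tag{6}$$

**Step 3: slides, merges and splits.** For an edge $e$ of $t$ with $r_e\ge1$, let
$$D_e(t,r)=G(t,r-\mathbf 1_e)-G(t,r).$$
This is zero unless $e$ is inner.

Regard $\Sigma_1$ as a sum over unordered pairs $\{T,T^*\}$. If $T\to T^*$ is a merge on $e$, the squared difference is $D_e(t,r)^2$, which we charge to $T$. This also accounts for the inverse split.

If $T\to T^*$ is a slide from $e$ to $e'$, then $r-\mathbf 1_e=r^*-\mathbf 1_{e'}$. The squared difference is
$$\big(D_e(t,r)-D_{e'}(t,r^*)\big)^2\le2D_e(t,r)^2+2D_{e'}(t,r^*)^2.$$
We charge the first term to $T$. We charge the second to $T^*$, where the inverse flip is a slide off $e'$.

Thus each tree pays $D_e^2$ for each merge on $e$ and $2D_e^2$ for each slide off $e$. Since $\frac{k-1}2+4=\frac{k+7}2$, Lemma 3 gives
$$\Sigma_1\le\frac{b-1}2\;\mathbb E\sum_{e:\,r_e\ge1}(r_e+7)\,D_e(t,r)^2.$$

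The function $G$ is affine in the probability that $e\in A$, and $a_{k-1}-a_k=\delta_k$. Hence
$$D_e(t,r)=\delta_{r_e}\,\mathbb E\big[\Delta(t,A\cup\{e\},e)\mid t,r\big],\qquad
\Delta(t,B,e)=\Phi(t,B)-\Phi(t,B\setminus\{e\}).$$
Set $\gamma(k)=\frac{b-1}2(k+7)\delta_k^2$. By Jensen's inequality,
$$\Sigma_1\le\mathbb E\sum_e\gamma(r_e)\,\Delta(t,A\cup\{e\},e)^2.\tag{7}$$

**Step 4: bounding $\Delta$.** For a triple $(t,B,e)$, write $I_1=I(t,B)$ and $I_0=I(t,B\setminus\{e\})$. There are two cases.

* If $e\in I_1$, then $I_0=I_1\setminus\{e\}$. Put $X=I_1$, $J=I_0$ and $H=\{e\}$. Flips in $X$ preserve $I_1$ by Lemma 4, and hence also $I_0$.
* If $e\notin I_1$, then $I_1\subseteq I_0$. Put $X=I_0$, $J=I_1$ and $H=I_0\setminus I_1$. Every edge of $H$ is a neighbour of $e$ lying in $B$. Flips in $X$ preserve both $I_0$ and $I_1$, by Lemma 4 applied to $B\setminus\{e\}$ and to $B$.

In both cases the edges of $X$ are pairwise non-adjacent. The triples are therefore partitioned into $X$-cubes, on each of which $J$ and $H$ are constant and
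$$\Delta=\pm P_J(1-P_H)f.$$
Apply (3) on each cube. By (5) and (7),
$$\Sigma_1\le\mathbb E\sum_e\gamma(r_e)\Big[\big(Q_ef(t)\big)^2+\sum_{g\sim e}\mathbf 1_{\{g\in A\}}\big(Q_gf(t)\big)^2\Big].$$

By (4), $\Gamma:=\sum_k\gamma(k)=\frac{b-1}{2h}$. Lemma 2(3) gives
$$\mathbb E[\gamma(r_e)\mid t]\le q\Gamma,\qquad
\mathbb E[\gamma(r_e)\mathbf 1_{\{g\in A\}}\mid t]\le q^2\,\Gamma\sum_ka_k\le q\Gamma\rho\quad(g\neq e).$$
Each $g$ has at most four inner neighbours. So by (2),
$$\Sigma_1\le q\Gamma(1+4\rho)\,\frac{\mathcal E_m(f)}b .$$
Adding (6) completes the proof. ∎

From now on take
$$L=120,\qquad K=10^8.$$

**Corollary 7.** *If $m\ge4$ and $n\ge Km$, then $\mathcal E_n(Rf)\le K^{-3/5}\,\mathcal E_m(f)$ for every $f$.*

*Proof.* Take $q=10^{-4}$. We have $h=\sum_{i=8}^{127}1/i\ge\ln16>2.77$, so $4\rho<0.018$. Also $\frac{b-1}{2b}\le\frac13$. The bracket in Proposition 6 is thus less than
$$0.018+\frac{1.018}{8.31}<0.141<\frac17 .$$
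Since $7^5>10^4$, we have $10^{-4}/7<10^{-24/5}=K^{-3/5}$. ∎

## 5. A statistic that survives lifting

It remains to find a function whose variance is not destroyed by repeated lifting. Call a tree with four leaves *balanced* if each child of its top branch vertex has two leaves below it. For $T\in\Omega_n$, let $\varphi_n(T)\in[0,1]$ be the fraction of four-element sets $U$ of leaves for which $T|_U$ is balanced.

**Lemma 8.** *There are $\sigma>0$ and $n_*\ge 4$ such that $\operatorname{Var}\varphi_n\ge\sigma^2$ for all $n\ge n_*$.*

*Proof.* Every cladogram has exactly $2^{n-1}$ plane embeddings. So the unlabelled, unordered shape of $T$ has the same law in both models, and it suffices to treat the plane model.

Let $\kappa_n=|\Omega_n|$. This is the $(n-1)$st Catalan number, so $\kappa_n=\Theta(4^nn^{-3/2})$. One of the five trees in $\Omega_4$ is balanced, so $\mathbb E\varphi_n=1/5$ by Lemma 2(1).

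Consider the event that some branch vertex has left and right subtrees with $i$ and $j$ leaves, where $i,j\in[0.45n,0.49n]$. There is at most one such vertex. Collapsing its subtree to a marked leaf shows that each given pair $(i,j)$ has probability
$$\frac{\kappa_i\,\kappa_j\cdot k\kappa_k}{\kappa_n}=\Theta(n^{-2}),\qquad k=n-i-j+1,$$
uniformly over this range. There are $\Theta(n^2)$ pairs, so the probability of the event is bounded away from zero for large $n$.

On this event, for large $n$,
$$\varphi_n\ge\binom i2\binom j2\Big/\binom n4\ge6(0.45)^4-o(1)>0.24 .$$
Since the mean is $0.2$, the lemma follows. ∎

**Lemma 9.** *For $4\le m\le n$, we have $\|R\varphi_m-\varphi_n\|_1\le4/\sqrt m$.*

*Proof.* A uniform four-element subset of a uniform $m$-subset is uniform, so $\mathbb E[\varphi_m(t)\mid T]=\varphi_n(T)$. Let $U$ be an independent uniform four-element subset of $\{1,\dots,m\}$. Then
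$$\|R\varphi_m-\varphi_n\|_1\le\mathbb E|\varphi_m(t')-\varphi_m(t)|\le\mathbb P\big(t'|_U\ne t|_U\big).$$

The tree $t'$ arises from $t$ by flips at pairwise non-adjacent edges. None of these flips changes the leaf sets of the four branches at another of these edges.

Apply the classification in Lemma 3 with $U$ as the set of old leaves. If $t'|_U\ne t|_U$, then at one of the flipped edges of $t$, all four branches contain the root or a leaf of $U$. Thus one of the two inner edges of $t|_U$ carries no young tree in the decomposition of $(t,U)$.

Since $t$ is uniform, Lemma 2(3), with sizes $(4,m)$ in place of $(m,n)$, bounds the probability of this by $2\sqrt{4/m}$. ∎

## 6. Proof of Theorem 1

Fix an integer $M\ge n_*$ with $8/\sqrt M\le\sigma^2/4$. By decreasing $c$, we may assume $n\ge M$. Choose $\ell\ge0$ with
$$MK^\ell\le n<MK^{\ell+1},$$
and put $n_j=\lfloor n/K^{\ell-j}\rfloor$ for $0\le j\le\ell$. Then $M\le n_0<KM$, $n_j\ge Kn_{j-1}$ and $n_\ell=n$.

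Let $R_j$ be the lifting operator from functions on $\Omega_{n_{j-1}}$ to functions on $\Omega_{n_j}$. Define
$$f_0=\varphi_{n_0},\qquad f_j=R_jf_{j-1}\quad(1\le j\le\ell).$$
All these functions take values in $[0,1]$.

**Energy.** A tree in $\Omega_{n_0}$ has fewer than $2n_0$ flips, so $\mathcal E_{n_0}(f_0)\le KM$. By Corollary 7,
$$\mathcal E_n(f_\ell)\le KM\cdot K^{-3\ell/5}\le(KM)^{8/5}\,n^{-3/5}.$$

**Variance.** By Lemmas 5 and 9,
$$\|f_j-\varphi_{n_j}\|_1\le\|f_{j-1}-\varphi_{n_{j-1}}\|_1+\frac4{\sqrt{n_{j-1}}}.$$
Sum over $j$ and use $|f_\ell-\varphi_n|\le1$. This gives
$$\|f_\ell-\varphi_n\|_2^2\le\|f_\ell-\varphi_n\|_1\le\frac4{\sqrt M}\sum_{j\ge0}K^{-j/2}\le\frac8{\sqrt M}\le\frac{\sigma^2}4 .$$
By Lemma 8 and the triangle inequality for standard deviations, $\operatorname{Var}f_\ell\ge\sigma^2/4$.

Substituting $f_\ell$ into (1), we conclude that
$$t_{\rm rel}\ \ge\ \frac{\sigma^2}{4(KM)^{8/5}}\,(n-2)\,n^{3/5}\ \ge\ c\,n^{8/5}.\qquad∎$$

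**Remark.** The exponent $8/5$ is not sharp. For triangulations, the bracket in Proposition 6 is less than $0.018+1.018/11.08<1/9$. The same proof then gives the exponent $\frac32+\frac18\log_{10}9>1.619$. We do not determine the true exponent, which by [3] is at most $2$.
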